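\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\MAD}{\textsf{MAD}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\IA}{\mathcal{I}(\mathcal{A})}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Lim}{\operatorname{lim}}
\newcommand{\sh}{\operatorname{sh}}
\begin{document}

\title{There may be no Cohen-indestructible \textsf{MAD} families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Starting from a measurable cardinal, we build a model in which one Cohen real destroys every \MAD{} family. Equivalently, the model has no tight \MAD{} families. This answers a question of Stepr\={a}ns. The model does have a weakly tight \MAD{} family.
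\end{abstract}

\section*{Introduction}

For $X,Y\subseteq\omega$, we say that $X$ \emph{hits} $Y$ if $X\cap Y$ is infinite. Otherwise the two sets are \emph{almost disjoint}, written $X\perp Y$. A \MAD{} \emph{family} is an infinite family $\A\subseteq[\omega]^{\omega}$ of pairwise almost disjoint sets such that every infinite set hits one of them. We write $\IA$ for the ideal generated by $\A$ and the finite sets, and call the sets outside this ideal \emph{positive}.

\begin{definition}
Let $\A$ be a \MAD{} family.
\begin{enumerate}
\item $\A$ is \emph{Cohen-indestructible} if it is still maximal after adding a Cohen real.
\item $\A$ is \emph{tight} if, given positive sets $X_n$ $(n\in\omega)$, some $B\in\IA$ hits all of them.
\item $\A$ is \emph{weakly tight} if, given positive sets $X_n$ $(n\in\omega)$, some $B\in\IA$ hits $X_n$ for infinitely many $n$.
\end{enumerate}
\end{definition}

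Tight families are Cohen-indestructible, and every Cohen-indestructible family has a tight restriction (see \cite{Kurilic} and \cite{HG}). Kunen \cite{Kunen} built a Cohen-indestructible family from \textsf{CH} in order to show that $\mathfrak{a}=\omega_1$ in the Cohen model. Whether any hypothesis is needed is one of the basic problems of the subject. It is Problem 1 in \cite{BGHR}.

\begin{problem}[Stepr\={a}ns \cite{Steprans}]
Does \textsf{ZFC} prove that there is a Cohen-indestructible \MAD{} family?
\end{problem}

The closest earlier results are these:

\begin{enumerate}
\item (Hru\v{s}\'{a}k \cite{Hrusak}, Kurili\'{c} \cite{Kurilic}, Hru\v{s}\'{a}k and Garc\'{\i}a Ferreira \cite{HG}) Such a family exists under each of $\mathfrak{b}=\mathfrak{c}$, $\mathfrak{a}<\mathsf{cov}(\mathcal{M})$ and $\Diamond(\mathfrak{b})$.

\item (Pelayo-G\'{o}mez \cite{Pelayo}) Such a family exists if $\mathfrak{d}=\omega_1$.

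\item (Guzm\'{a}n \cite{Guzman}) \textsf{ZFC} proves that there is a $+$-Ramsey \MAD{} family. Being $+$-Ramsey is a consequence of Cohen-indestructibility, and even of Miller-indestructibility.

\item (Raghavan \cite{RagFunctions}) In the Cohen model there are no tight families of size $\mathfrak{c}$, although there are some of size $\omega_1$.

\item (Raghavan \cite{RagModel}) Consistently, there are no strongly separable \MAD{} families.
\end{enumerate}

We show that the answer to the problem is negative, provided that a measurable cardinal is consistent.

\begin{theorem}\label{main}
Assume \textsf{GCH} and let $\kappa$ be measurable. There is a ccc forcing extension in which:
\begin{enumerate}
\item There are no tight \MAD{} families and no Cohen-indestructible \MAD{} families.
\item $\mathfrak{p}=\mathfrak{s}=\kappa^+<\mathfrak{a}=\mathfrak{c}$.
\item There is a weakly tight \MAD{} family.
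\end{enumerate}
\end{theorem}

Assuming \textsf{GCH} costs no consistency strength, by Silver's theorem that it holds in the inner model for one measurable cardinal.

The forcing is spread along a homogeneous linear order $L$. Families of size less than $\mathfrak{c}$ are destroyed by taking an ultrapower at every point of $L$. This use of ultrapowers of ccc forcings is due to Shelah \cite{Shelah}, and we also owe to that paper the idea of combining an ill-founded order with restricted memory. To deal with a family of size $\mathfrak{c}$, we find many isomorphic names that approach a gap of $L$ from the left. We then show that a set hitting countably many copies placed on the right of the gap must also hit the copies on the left. This contradicts tightness if the copies on the right are positive. Making them positive is the main difficulty, and for this we add generic reals that we call selectors. For cardinal invariants we follow \cite{Blass}.

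\section*{Preliminaries}

We include the short proof of the known implication that reduces the problem to tightness.

\begin{proposition}[\cite{Kurilic}, \cite{HG}]\label{cohen}
If there are no tight \MAD{} families, then a Cohen real destroys every \MAD{} family.
\end{proposition}

\begin{proof}
Let $\A$ be \MAD{}. Its trace on a positive set is a \MAD{} family on that set, and is not tight. So there are positive sets $Z_s$ $(s\in\omega^{<\omega})$ such that $Z_{s^\frown n}\subseteq Z_s$ and, for each $s$, every $B\in\IA$ is almost disjoint from some $Z_{s^\frown n}$. If $c\in\omega^\omega$ is a Cohen real, any pseudointersection of $\{Z_{c\upharpoonright n}\mid n\in\omega\}$ is almost disjoint from all members of $\A$.
\end{proof}

The next result is used only for part 3 of Theorem \ref{main}.

\begin{theorem}[\cite{RS}, \cite{MRS}]\label{weak}
If $\mathfrak{s}\leq\mathfrak{b}$, then there is a weakly tight \MAD{} family.
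\end{theorem}

From here on the ground model $V$ satisfies \textsf{GCH}, and $D$ is a $\kappa$-complete nonprincipal ultrafilter on the uncountable cardinal $\kappa$. The words \emph{almost all $\alpha$} refer to $D$. Put
\[
\mu=\kappa^{+\kappa^+},\qquad\theta=\mu^+,\qquad\lambda=\theta^+.
\]
A set is \emph{small} if it has size less than $\mu$. The power set of a small set is small, and so is a union of $\kappa$ small sets.

Let $\eta$ be Hausdorff's saturated order of size $\theta$. It is the unique linear order of that size with a point between $A$ and $B$ whenever $A<B$ are subsets, possibly empty, of size less than $\theta$. If $S'$ is a linear order of size at most $\theta$, then every embedding of a small subset of $S'$ into $\eta$ extends to $S'$. Every isomorphism between small subsets of $\eta$ extends to an automorphism.

Let $L$ be the ordered sum $\sum_{\gamma<\lambda}L_\gamma$, where $L_\gamma$ is a copy of $\eta$ if $\mathrm{cf}(\gamma)\neq\theta$, and
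\[
L_\gamma=\cdots+K^\gamma_2+K^\gamma_1+K^\gamma_0
\]
if $\mathrm{cf}(\gamma)=\theta$. Here each $K^\gamma_n$ is a copy of $\eta$. Put $J_\gamma=\bigcup_{\beta<\gamma}L_\beta$, and let $\Gamma$ be the automorphism group of $L$.

\begin{lemma}\label{order}
Every small subset of $L$ is bounded, and every interval $(a,b)$ of $L$ is a copy of $\eta$. Hence an isomorphism between small subsets of $(a,b)$ extends to a member of $\Gamma$ that is the identity outside $(a,b)$.
\end{lemma}

\begin{proof}
Bounded intervals have size at most $\theta$, so it suffices to find a point between any $A<B$ of size less than $\theta$. If $A$ is empty, use $L_0$. If there is a last summand of type $\eta$ that meets $A$, use that summand. Otherwise $\{\beta\mid A\cap L_\beta\neq\emptyset\}$ has no maximum. Its supremum $\gamma$ has cofinality less than $\theta$, and we use $L_\gamma$.
\end{proof}

A \emph{tuple} is a nonempty injective sequence in $L$ of length less than $\mu$. We often identify a tuple with its range. Tuples $u,u'$ of the same length are \emph{similar} if $u(\xi)\mapsto u'(\xi)$ preserves the order. An \emph{end} is an initial segment of $L$ of cofinality $\theta$ or $\lambda$. A \emph{tail} of an end $J$ is a set $J\cap(a,\infty)$ with $a\in J$. Every small set is disjoint from some tail of $J$.

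\section*{The construction of the forcing}

We will define \emph{objects} of two sorts, coordinates and promises. A \emph{coordinate} $x$ stands for a generic subset of $\omega$. A \emph{literal of $x$} is a triple $(x,i,\varepsilon)$ with \emph{index} $i\in\omega$ and $\varepsilon\in2$. It says that $i\in x$ if $\varepsilon=1$ and that $i\notin x$ if $\varepsilon=0$. An \emph{atom} is a literal or a promise. A \emph{name} is a sequence $\dot Z=\langle\dot Z_i\mid i\in\omega\rangle$ of countable sets of finite sets of atoms.

A \emph{promise} has an \emph{owner} $x$, which is a coordinate, a \emph{start} $m\in\omega$, and a \emph{target} $\dot Z$, which is a name. It says that $x\setminus m\subseteq\dot Z$. It may also have a \emph{guard}, an atom that must be asserted along with it. The \emph{constituents} of a promise are its guard and the atoms that occur in its target. An atom \emph{mentions} $x$ if it is a literal of $x$ or a promise owned by $x$.

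Objects are generated in $\kappa^+$ stages by the rules below, each rule being applied to objects of earlier stages. Different rules give different objects, and the \emph{rank} of an object is the first stage at which it appears. In the same recursion we give each object a \emph{time} in $L$, say which subsets of $L$ \emph{support} it, and let $\pi\in\Gamma$ act on it by replacing every point $z$ with $\pi(z)$. A literal has the rank, time and supports of its coordinate. A set supports a name, or a set of atoms, if it supports all the atoms involved.

The first three rules give the \emph{basic} objects. A basic coordinate has a time $t$ and a \emph{label} $w$, which is a function from a small subset of $\mu$ into $(-\infty,t)$. Its supports are the sets that contain $t$ and the range of $w$. A basic promise has the time of its owner.

\begin{enumerate}
\item \emph{Markers.} These are the triples $\langle t,w,\zeta\rangle$ with $|w|\leq\kappa$ and $\zeta<\kappa$. They own no promises.

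\item \emph{Mathias coordinates.} These are the triples $x=\langle t,w,\mathcal{Z}\rangle$, where $\mathcal{Z}$ is a set of at most $\kappa$ names supported by the range of $w$. For $m\in\omega$ and $\dot Z\in\mathcal{Z}$ there is a promise with owner $x$, start $m$, target $\dot Z$ and no guard. It has the same supports as $x$.

\item \emph{Selectors.} A basic selector $x$ is given by points $s,t$ and similar tuples $v_j$ $(j\leq\omega)$ such that
\[
s<v_0<v_1<\cdots<v_\omega<t.
\]
Its time is $t$, and its label is the concatenation of $s$ and the $v_j$. For $j<\omega$, let $\pi^x_j\in\Gamma$ send $v_\omega$ to $v_j$ and be the identity outside $(s,t)$. For $m\in\omega$ and each atom $e$ supported by $(-\infty,s)\cup v_\omega$ there is a promise $[x,m,e]$. It has owner $x$, start $m$, guard $e$ and target $\langle\{\{\pi^x_je\}\}\mid j\in\omega\rangle$. Its supports are the sets that support both $x$ and $e$.

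\item \emph{Limits.} Let $l\in L$, and let $a_\alpha$ $(\alpha<\kappa)$ be objects of one sort with times below $l$. If almost all $a_\alpha$ are equal, then $\Lim_la_\alpha$ is their common value. Otherwise $\Lim_la_\alpha$ is a new object of that sort, namely the pair formed by $l$ and the element that the sequence represents in the ultrapower of $V$. We call it a \emph{proper limit}. Its time is $l$, and its supports are the sets that contain $l$ and support almost all $a_\alpha$.
\end{enumerate}

Since $D$ is countably complete, $\Lim_l$ extends as in any ultrapower to literals, to finite and countable sets, and to names. The owner, start, guard and target of a limit of promises are the limits of the owners, starts, guards and targets. A limit of markers is again called a marker, and likewise for Mathias coordinates and selectors.

The following facts are immediate by induction on rank.

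\begin{itemize}
\item Every object has a small support. Its supports are closed under supersets and finite intersections. They all contain its time $t$, and $(-\infty,t]$ is one of them.
\item $\Gamma$ preserves ranks and all the structure above. Automorphisms that agree on a support of an object agree on the object. In particular, rule 3 does not depend on the choice of $\pi^x_j$.
\item A support of a promise also supports its owner and its constituents.
\item A set of size $\theta$ supports at most $\theta$ objects. There are $\lambda$ objects in all.
\end{itemize}

A set of atoms is \emph{closed} if it contains the constituents of its promises and all literals of the coordinates it mentions. The set $F(S)$ of atoms supported by $S$ is closed.

Let $U_l$ be the set of all objects and literals of the form $\Lim_la_\alpha$. It is the ultrapower of the structure formed by those with time below $l$, and its atoms form a closed set. An object of time $l$ is outside $U_l$ exactly when it is basic. Thus a promise of time at most $l$ is in $U_l$ if and only if its owner is.

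In what follows, induction on a finite list of objects means induction on the natural sum of the ordinals $\mathrm{rank}+1$. If the list lies in $U_l$ and has a member of time $l$, then almost all of its component lists are smaller in this sense.

For a selector $x$, let $H_x$ be the set of guards of its promises.

\begin{lemma}\label{sel}
Let $x$ be a selector.
\begin{enumerate}
\item For $e\in H_x$ and $m\in\omega$ there is exactly one promise $[x,m,e]$ with owner $x$, start $m$ and guard $e$. It is supported by every set that supports $x$ and $e$. Its target has the form $\langle\{\{\sigma^x_je\}\}\mid j\in\omega\rangle$, where the atoms $\sigma^x_je$ do not depend on $m$.
\item The relation $e\in H_x$ and the operations $[x,m,e]$ and $\sigma^x_je$ commute with limits.
\item Consider a property of a selector $x$ and finitely many members of $H_x$ that is preserved by limits. If it holds whenever $x$ is basic and these atoms are supported by $(-\infty,s)\cup v_\omega$, then it always holds.
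\item $H_x$ is closed and does not mention $x$. If it mentions a selector $y$ and $e\in H_x\cap H_y$, then $[y,m,e]\in H_x$.
\item If $x$ is basic, then every $e\in H_x$ is supported by $(L\setminus[s,t])\cup v_\omega$, and $\sigma^x_je=\pi^x_je$.
\end{enumerate}
\end{lemma}

\begin{proof}
For uniqueness in 1, take two such promises and let $l$ be the later of their times. If $x\notin U_l$, both are basic and so they are equal. Otherwise both are in $U_l$, and we apply induction to their components. It follows that if $[x,m,e]$ is a proper limit of time $l$, then so is $x$ or $e$. With this remark, the rest of 1 is an induction on rank. In particular, the time of $[x,m,e]$ is the later of the times of $x$ and $e$, so 2 is an instance of \L o\'{s}'s theorem.

For 3, let $l$ be the latest time of $x$ and the given atoms. If $x\notin U_l$, the corresponding promises are basic, and we are in the assumed case. Otherwise these promises and their guards are in $U_l$, and induction applies. Parts 4 and 5 hold in the assumed case by 1 and the facts about supports, so they follow from 3.
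\end{proof}

\begin{definition}
A set $p$ of atoms is \emph{coherent} if:
\begin{enumerate}
\item It never contains both $(x,i,0)$ and $(x,i,1)$.
\item It contains the guards of its promises.
\item If it contains a promise with owner $x$, start $m$ and target $\dot Z$, and also a literal $(x,i,1)$ with $i\geq m$, then it includes a member of $\dot Z_i$.
\end{enumerate}
$\PP$ is the set of finite coherent sets, ordered by reverse inclusion.
\end{definition}

The group $\Gamma$ acts on $\PP$ by automorphisms. The intersection of a condition with a closed set is a condition. If $G$ is generic, a coordinate $x$ is interpreted as $\{i\mid(x,i,1)\in\bigcup G\}$, and a name $\dot Z$ as
\[
Z=\{i\mid\text{some member of }\dot Z_i\text{ is included in }{\textstyle\bigcup}G\}.
\]

\begin{lemma}\label{finite}
Let $d$ be a coherent set with only finitely many literals of each coordinate. Then every finite subset of $d$ is included in a condition.
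\end{lemma}

\begin{proof}
There is no infinite sequence of promises $r_n$ in which each $r_{n+1}$ is a constituent of $r_n$. To see this, take one with $r_0$ of least rank. If $r_0$ is basic, then $r_1$ has smaller rank. If $r_0$ is a proper limit of time $l$, then all $r_n$ are in $U_l$, and by countable completeness almost every component sequence is a smaller counterexample.

Now start with the finite set. For each promise obtained, add finitely many of its constituents in $d$ that verify clauses 2 and 3 for it in $d$. By K\"{o}nig's lemma the result is finite, and it is coherent.
\end{proof}

\begin{lemma}\label{ccc}
If two conditions have the same literals of every coordinate that both mention, then their union is a condition. Consequently $\PP$ is ccc.
\end{lemma}

\begin{proof}
The first statement is clear from the definition. For the second, apply the $\Delta$-system lemma to the finite sets of coordinates mentioned.
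\end{proof}

It follows that every subset of $\omega$ in $V[G]$ has a name in our sense, and that $\mathfrak{c}\leq\lambda$ in $V[G]$. Let $\PP_{<l}\subseteq\PP^l\subseteq\PP_{\leq l}$ be the sets of conditions included in $F((-\infty,l))$, in $U_l$ and in $F((-\infty,l])$, respectively. Then $\PP^l$ is the ultrapower of $\PP_{<l}$.

\begin{lemma}\label{complete}
$\PP_{<t}$, $\PP^t$ and $\PP_{\leq t}$ are complete suborders of $\PP$ for every $t\in L$.
\end{lemma}

\begin{proof}
They come from closed sets, so they compute compatibility correctly. It remains to find reductions. Recall that a reduction of $p$ to a suborder is an element of it all of whose extensions in it are compatible with $p$. We make two observations.

First, if $p\in\PP_{\leq l}$ and $q\in\PP^l$ extends $p\cap U_l$, then $p\cup q$ is a condition. So $p\cap U_l$ is a reduction of $p$ to $\PP^l$.

Second, if $p=\Lim_lp_\alpha\in\PP^l$, then almost every $p_\alpha$ is a reduction of $p$ to $\PP_{<l}$. Otherwise, for almost all $\alpha$ there is $q_\alpha\leq p_\alpha$ in $\PP_{<l}$ that is incompatible with $p$, and hence with almost all $p_\beta$. By $\kappa$-completeness we could then pick an uncountable antichain among the $q_\alpha$.

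Now let $\mathbb{Q}$ be one of the three suborders, let $p\notin\mathbb{Q}$, and let $l$ be the latest time in $p$. Use the first observation if $p\notin\PP^l$, and the second if $p\in\PP^l$. Either way we get a reduction of $p$ to a suborder that includes $\mathbb{Q}$, and it can be taken smaller than $p$ in the sense of our induction. A reduction of it to $\mathbb{Q}$ is a reduction of $p$.
\end{proof}

\begin{proposition}\label{alarge}
$\PP$ forces $\mathfrak{p}>\kappa$ and $\mathfrak{a}=\mathfrak{c}=\lambda$.
\end{proposition}

\begin{proof}
Suppose $p_*$ forces that a set $\mathcal{Z}$ of at most $\kappa$ names has all its finite intersections infinite. Take a Mathias coordinate $x=\langle t,w,\mathcal{Z}\rangle$ with $p_*\in\PP_{<t}$, and let $p\leq p_*$ be in $\PP_{\leq t}$. Any basic promise of $x$ with a large start can be added to $p$. Moreover, for arbitrarily large $i$ there is $q\leq p\cap U_t$ in $\PP^t$ that includes a member of $\dot Z_i$ for each target $\dot Z$ of a promise of $x$ in $p$. For such large $i$, the set $p\cup q\cup\{(x,i,1)\}$ is a condition. So $p_*$ forces $x$ to be an infinite pseudointersection of $\mathcal{Z}$. This gives $\kappa<\mathfrak{p}\leq\mathfrak{a}$.

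The rest is Shelah's argument from \cite{Shelah}. Suppose $p_*$ forces that the sets $\dot A_\xi$ $(\xi<\nu)$ are infinite and pairwise almost disjoint, where $\kappa\leq\nu\leq\theta$. Choose $l$ so that $(-\infty,l)$ supports $p_*$ and all these names, and let $\dot A=\Lim_l\dot A_\alpha$. Fix $\xi<\nu$. For almost all $\alpha$ the following holds in $\PP_{<l}$: for every $p\leq p_*$ there are $q\leq p$ and $m$ such that no extension of $q$ puts a number $k\geq m$ into both $\dot A_\alpha$ and $\dot A_\xi$. By \L o\'{s}'s theorem the same holds in $\PP^l$ for $\dot A$ and $\dot A_\xi$. So $p_*$ forces $\dot A\perp\dot A_\xi$, and in the same way it forces that $\dot A$ is infinite. By Lemma \ref{complete} these statements are also forced in $\PP$. Hence the family is not maximal.
\end{proof}

\section*{Copies of a name}

\begin{definition}
Let $a\in L$, let $u$ be a tuple above $a$, and let $\dot X$ be a name supported by $(-\infty,a]\cup u$. For a similar tuple $u'$ above $a$, put $\dot X(u')=\pi\dot X$, where $\pi\in\Gamma$ fixes $(-\infty,a]$ pointwise and sends $u$ to $u'$. The function $\tau:u'\mapsto\dot X(u')$ is a \emph{type} with \emph{root} $a$, and its values are its \emph{copies}.
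\end{definition}

A copy is always considered together with its tuple. It \emph{lies in} a set if its tuple does, and a sequence of copies is \emph{increasing} if each tuple is entirely below the later ones. Types and sequences of copies always belong to $V$. We use the same terms with a countable family of names in place of $\dot X$.

A type is determined by its root $a$ and one copy in a fixed interval $(a,b)$. So there are at most $\theta$ types with a given root.

\begin{lemma}\label{delta}
Every sequence $\langle\dot X_\alpha\mid\alpha<\lambda\rangle$ of names has a subsequence of length $\lambda$ that is an increasing sequence of copies of one type. The root can be taken arbitrarily high, and the tuple of $\dot X_\alpha$ can be required to contain a given small subset of $L\setminus J_\alpha$.
\end{lemma}

\begin{proof}
Take small supports $S_\alpha\not\subseteq J_\alpha$ that contain the given sets. By Fodor's lemma on the ordinals of cofinality $\theta$, there is $a$ such that $S_\alpha\cap J_\alpha\subseteq(-\infty,a]$ and $a\in J_\alpha$ for $\lambda$ many $\alpha$. Any higher $a$ works too. Enumerate $S_\alpha\setminus J_\alpha$ as a tuple. Then $\lambda$ many of these $\alpha$ give the same type, and we thin them out to an increasing sequence.
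\end{proof}

\begin{lemma}\label{shift}
Let $I,S\subseteq L$ with $L\setminus I\subseteq S$. Suppose that $\pi_j\in\Gamma$ $(j\in\omega)$ fix $L\setminus I$ pointwise and that the sets $\pi_j[S\cap I]$ are pairwise disjoint. If $p\in\PP$ and $c=p\cap F(S)$, then $p\cup\pi_jc$ is a condition for all large $j$.
\end{lemma}

\begin{proof}
Let $y$ be mentioned in $c$. If $\pi_jy=\pi_ky$ for some $j\neq k$, then this coordinate is supported by $\pi_j[S]\cap\pi_k[S]=L\setminus I$, and so it equals $y$. Therefore, for large $j$, every coordinate mentioned in both $p$ and $\pi_jc$ is supported by $L\setminus I$. It has the same literals in $p$, $c$ and $\pi_jc$. Now apply Lemma \ref{ccc}.
\end{proof}

In the next lemma $R$ is a Borel relation coded in $V$, and $B$ may code countably many reals.

\begin{lemma}\label{rec}
Let $\tau$ be a type and let $I$ be a tail of an end. Suppose that $I$ is above the root of $\tau$ and that $\dot B$ is supported by $L\setminus I$. The following hold in $V[G]$.
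\begin{enumerate}
\item If $R(B,X)$ holds for some copy of $\tau$ lying in $I$, then it holds for some term of every increasing $\omega$-sequence of copies lying in $I$.
\item If $R(B,X)$ holds for all terms of one such sequence, then it holds for every copy lying in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ force $R(\dot B,\dot X(u))$, where $u\subseteq I$, and let $u_0<u_1<\cdots$ be similar tuples in $I$. Take a small support $S_0\supseteq u$ of $p$ and pairwise disjoint open intervals $I_j$ with $u_j\subseteq I_j\subseteq I$. By Lemma \ref{order} there is $\pi_j\in\Gamma$ that fixes $L\setminus I$ pointwise, sends $u$ to $u_j$ and maps $S_0\cap I$ into $I_j$. By Lemma \ref{shift}, $p\cup\pi_jp$ is a condition for large $j$, and it forces $R(\dot B,\dot X(u_j))$. This proves 1 by density. Part 2 is part 1 for the negation of $R$.
\end{proof}

\begin{lemma}\label{infinite}
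Every basic selector is forced to be infinite.
\end{lemma}

\begin{proof}
Given $x$ and $p$, apply Lemma \ref{shift} with $I=[s,t]$, $S=(L\setminus I)\cup v_\omega$ and $\pi_j=\pi^x_j$. By Lemma \ref{sel}, $c$ contains the guards of all promises of $x$ in $p$, and $\pi^x_j$ agrees with $\sigma^x_j$ on them. Also $\pi^x_jc$ does not mention $x$. So $p\cup\pi^x_jc\cup\{(x,j,1)\}$ is a condition for all large $j$.
\end{proof}

We now attach to each type $\tau:u\mapsto\dot X(u)$ a type $\tau^*$ with the same root. Since $\mu$ is a strong limit, a tuple $u$ in the domain of $\tau$ can be prolonged to a tuple $u^+$ with this property:
\begin{equation}\label{rich}
\parbox{0.8\textwidth}{Every linear order obtained by adding at most $\kappa$ points to $u$ embeds into $u^+$ by a map that is the identity on $u$.}
\end{equation}
Indeed, a $(|u|+\kappa)^+$-saturated dense order of size $2^{|u|+\kappa}$ containing $u$ will do. Fix one such $u^+$.

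Consider a basic selector $x$ whose point $s$ is above the root and whose tuples $v_j$ are similar to $u^+$. Let $u_j$ be the part of $v_j$ that corresponds to $u$, and define a name $\dot Y$ by
\[
\dot Y_k=\{z\cup\{(x,j,1)\}\mid j\in\omega,\ z\in\dot X(u_j)_k\}.
\]
Thus $Y=\bigcup_{j\in x}X(u_j)$. These names are the copies of $\tau^*$, the tuple of $\dot Y$ being the label of $x$ followed by its time. We say that $\dot Y$ is \emph{built on} the sequence $\langle\dot X(u_j)\mid j\in\omega\rangle$. By Lemma \ref{infinite}, $Y$ is the union of infinitely many terms of that sequence. Every increasing $\omega$-sequence of copies of $\tau$ in a tail of an end has a copy of $\tau^*$ built on it in the same tail.

\begin{definition}
Work in $V[G]$. Let $J$ be an end containing the root of $\tau$, and let $B\subseteq\omega$. We write \emph{$B\perp\tau$ at $J$} if every tail of $J$ contains a copy of $\tau$ that is almost disjoint from $B$. We write \emph{$\tau\subseteq^*B$ at $J$} if $(\omega\setminus B)\perp\tau$ at $J$.
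\end{definition}

The two main properties of $\PP$ are the following. They are proved in the next section.

\begin{proposition}\label{star}
If $B\perp\tau$ at $J$, then $B\perp\tau^*$ at $J$.
\end{proposition}

\begin{proposition}\label{gap}
Let $\delta<\lambda$ have cofinality $\theta$, and let $\langle\dot X_n\mid n\in\omega\rangle\in V$ be copies of $\tau$ with $\dot X_n$ lying in $K^\delta_n$. If $B\perp\tau$ at $J_\delta$, then $B\perp X_n$ for some $n$.
\end{proposition}

\section*{Moving a condition}

Both propositions are proved by moving a condition that forces $\dot B\cap\dot X\subseteq m$. Note that $p$ forces this if and only if
\begin{equation}\label{force}
\text{no condition includes }p\cup b\cup z\text{ with }k\geq m,\ b\in\dot B_k\text{ and }z\in\dot X_k.
\end{equation}
Before moving $p$, we must remove the coordinates that tie the tuple of $\dot X$ to other points of $L$.

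Fix a nonempty convex set $I\subseteq L$ and a small set $u\subseteq I$. Let $I^-$ be the set of points below $I$.

\begin{definition}
A basic coordinate is \emph{tame} if it is a marker, or is supported by $L\setminus I$, or is supported by $I^-\cup u$. A literal, or a basic promise of a Mathias coordinate, is tame if the coordinate it mentions is. A basic promise $[x,m,e]$ is tame if $x$ and $e$ are. A limit is tame if almost all its components are. Everything else is \emph{wild}. A condition is tame if its atoms are.
\end{definition}

\begin{lemma}\label{tame}
\begin{enumerate}
\item Atoms supported by $L\setminus I$ or by $I^-\cup u$ are tame.
\item If $x$ is a tame selector and $e\in H_x$, then $e$, $\sigma^x_je$ and $[x,m,e]$ are all tame or all wild.
\item The tame atoms form a closed set. If a wild promise has a tame owner, then that owner is a selector.
\item Every tame atom has a support with at most $\kappa$ points in $I\setminus u$.
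\end{enumerate}
\end{lemma}

\begin{proof}
Parts 1 and 4 are inductions on rank, and so is 3 once we have 1 and 2.

For 2, by Lemma \ref{sel} we may assume that $x$ is basic and that $e$ is supported by $T=(-\infty,s)\cup v_\omega$. By induction on $e$, it is enough to check that a basic coordinate $y$ supported by $T$ is tame if and only if $\pi^x_jy$ is. We may assume that $y$ is not a marker.

Suppose $x$ is supported by $I^-\cup u$. Then no point of $T$ or of its image is above $I$. So each of $y$ and $\pi^x_jy$ is tame exactly when its time and label avoid $I\setminus u$. Within $T$, the map $\pi^x_j$ only moves $v_\omega$ to $v_j$, and both tuples avoid $I\setminus u$.

Suppose instead that $x$ is supported by $L\setminus I$. If $I\subseteq(s,t)$, then $y$ and $\pi^x_jy$ are both supported by $L\setminus I$. Otherwise $I$ is disjoint from $[s,t]$, so $\pi^x_j$ fixes $I$ pointwise and maps $I^-$ onto itself.
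\end{proof}

\begin{lemma}\label{drop}
For every $p\in\PP$ there are $N\in\omega$ and a tame condition $p_0$, containing the tame atoms of $p$, with the following property. Every tame $q\leq p_0$ has a common extension with $p$ in which all wild literals have index less than $N$.
\end{lemma}

\begin{proof}
Let $N$ exceed the indices of the literals of $p$. We will use markers to keep a tame record of the wild literals.

The coordinates mentioned in $p$ are obtained by iterated limits from a set $W$ of at most $\kappa$ basic coordinates. Two basic coordinates in the same $\Gamma$-orbit have labels with the same domain, and they are equal if their times and labels are. Choose a $\Gamma$-invariant function $\zeta$ from the basic coordinates to $\kappa$ that separates the orbits meeting $W$. Choose $Q\subseteq\mu$ of size at most $\kappa$ such that distinct labels of members of $W$ have distinct restrictions to $Q$. For a basic coordinate $y$ with time $t$ and label $w$, define its \emph{shadow} to be the marker
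\[
\sh(y)=\langle t,w\upharpoonright Q,\zeta(y)\rangle.
\]
Extend this by $\sh(\Lim_ly_\alpha)=\Lim_l\sh(y_\alpha)$ and $\sh(y,i,\varepsilon)=(\sh(y),N+i,\varepsilon)$.

Shadows are tame, and $\sh$ commutes with $\Gamma$. It is injective on $W$ and hence, by induction, on the iterated limits of members of $W$. Every support of $y$ supports $\sh(y)$. So, by part 3 of Lemma \ref{sel}, each $H_x$ contains the shadows of its literals.

Call a condition $c$ \emph{full} if:
\begin{enumerate}
\item[(a)] Whenever $y$ owns a promise in $c$ and $i<N$, one of $(y,i,0)$ and $(y,i,1)$ is in $c$.
\item[(b)] Every wild literal of $c$ has index less than $N$, and its shadow is in $c$.
\item[(c)] Whenever a tame selector $y$ owns a promise in $c$ and $e\in c\cap H_y$ is tame, $[y,N,e]\in c$.
\end{enumerate}

We first extend $p$ to a full condition $p'$. Add literals $(y,i,0)$ to get (a). Then add shadows to get (b). This gives a condition, because $\sh$ is injective on the coordinates involved, the new indices are at least $N$, and markers own no promises. Finally close under (c). The new promises have their guards, and their owners have no literals of index at least $N$. The closure is finite: in a nested promise $[y_1,N,[y_2,N,\ldots]]$ the owners are distinct, by part 4 of Lemma \ref{sel}. Let $p_0$ be the set of tame atoms of $p'$.

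For a full condition $c$, a tame selector $x$ and $j\in\omega$, put
\[
c^{x,j}=\sigma^x_j[c\cap H_x].
\]
We claim that $c^{x,j}$ is a full condition. By the closure properties of $H_x$, the set $c\cap H_x$ is full. Fullness and tameness commute with limits, so part 3 of Lemma \ref{sel} lets us assume that $x$ is basic. Then $\sigma^x_j$ is the restriction of an automorphism, and it preserves tameness and wildness by Lemma \ref{tame}. The claim follows. Note also that $|c^{x,j}|<|c|$ if $x$ owns a promise in $c$.

Now let $q\leq p_0$ be tame. Let $\mathcal{C}$ be the least family that contains $p'$ and is closed under the following step: if $c\in\mathcal{C}$, a tame selector $x$ owns a promise in $c$, $j\geq N$ and $(x,j,1)\in q$, then $c^{x,j}\in\mathcal{C}$. This is a finite family of full conditions.

The tame atoms of each member of $\mathcal{C}$ are in $q$. Indeed, suppose this holds for $c$, and consider a step from $c$ to $c^{x,j}$. A tame atom of $c^{x,j}$ is $\sigma^x_je$ for some tame $e\in c\cap H_x$. By (c), the tame promise $[x,N,e]$ is in $c$ and so in $q$. Hence $\sigma^x_je\in q$.

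It remains to show that $d=q\cup\bigcup\mathcal{C}$ is coherent. Its tame atoms are those of $q$. Its wild literals have index less than $N$ and have their shadows in $q$. So no two literals of $d$ contradict each other. Guards are clearly present.

For the last clause, let $r\in d$ be a promise with owner $y$, and let $(y,i,1)\in d$ with $i$ at least the start of $r$. If $r$ is tame, both atoms are in $q$. If $r$ is wild, pick $c\in\mathcal{C}$ with $r\in c$. When $i<N$, (a) gives $(y,i,1)\in c$, and we use the coherence of $c$. When $i\geq N$, the coordinate $y$ must be tame, so it is a selector and $(y,i,1)\in q$. If $e$ is the guard of $r$, then $\sigma^y_ie\in c^{y,i}\subseteq d$, as required.
\end{proof}

\begin{corollary}\label{reduce}
Let $p_*$ and $\dot B$ be supported by $L\setminus I$, and let $\dot X$ be supported by $I^-\cup u$. If some $p\leq p_*$ forces $\dot B\cap\dot X\subseteq m$, then some tame extension of $p_*$ forces it.
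\end{corollary}

\begin{proof}
Take $p_0$ from Lemma \ref{drop}. If a condition witnessed the failure of (\ref{force}) for $p_0$, its tame part would do so too. That part is compatible with $p$, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{star}]
Suppose $p_*$ forces that $\dot B\perp\tau$ at $J$. Let $I$ be any tail of $J$ above the root of $\tau$ such that $L\setminus I$ supports $p_*$ and $\dot B$. It is enough to find a copy $\dot Y$ of $\tau^*$ lying in $I$ and an extension of $p_*$ that forces $\dot B\perp\dot Y$.

There are a tuple $u\subseteq I$, a number $m$ and $p\leq p_*$ such that $p$ forces $\dot B\cap\dot X(u)\subseteq m$. By Corollary \ref{reduce} we may take $p$ tame with respect to $I$ and $u$. Choose a copy $\dot Y$ of $\tau^*$ lying in $I$ whose selector $x$ has $u_\omega=u$. By part 4 of Lemma \ref{tame} and property (\ref{rich}), we can apply an automorphism that fixes $(L\setminus I)\cup u$ pointwise and arrange that $p$ is supported by
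\[
S=(L\setminus I)\cup v_\omega.
\]
This keeps $p$ tame and does not move $p_*$, $\dot B$ or $\dot X(u)$. Note that $p$ does not mention $x$, since the time of $x$ is not in $S$.

Let $E$ be the closed set of tame atoms supported by $S$. For $e\in E$ we define an atom $\Pi e$, which says that $e$ holds at every place selected by $x$. If $L\setminus I$ supports $e$, put $\Pi e=e$. Otherwise use recursion on rank:
\begin{itemize}
\item If the time of $e$ is in $I$, then $e$ is supported by $I^-\cup v_\omega$. Put $\Pi e=[x,0,e]$.
\item If $e$ is a literal of a basic marker with time above $I$, put $\Pi e=e$.
\item If $e=[y,n,e']$ is basic with time above $I$, put $\Pi e=[y,n,\Pi e']$.
\item If $e=\Lim_le_\alpha$ is a proper limit with $l$ above $I$, put $\Pi e=\Lim_l\Pi e_\alpha$.
\end{itemize}
By tameness there are no other cases. In the third case $y$ is supported by $L\setminus I$ and $e'$ is not, so $I$ is below the point $s$ of $y$. Inductively, if $T$ supports $e$ then $T\cup I$ supports $\Pi e$. So the last two clauses make sense. The map $\Pi$ commutes with limits above $I$. It also commutes with the automorphisms that fix $I$ pointwise, and these include the maps $\pi^y_k$ in the third case. By induction, every $e\in E$ is therefore of one of these kinds:
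\begin{enumerate}
\item $e$ is supported by $L\setminus I$, and $\Pi e=e$.
\item $e\in H_x$, and $\Pi e=[x,0,e]$.
\item $e$ is a literal of a marker, $e\notin H_x$, and $\Pi e=e$.
\item $e=[y,n,e']$ with $y$ supported by $L\setminus I$, $\Pi e=[y,n,\Pi e']$, and $\sigma^y_k\Pi e'=\Pi\sigma^y_ke'$ for all $k$.
\end{enumerate}

Put $p'=p\cup\Pi[p]$. Its new atoms are promises that come from kinds 2 and 4. Those from kind 2 have their guards in $p$, and their owner $x$ has no literals in $p'$. For those from kind 4, the atoms required are the $\Pi$-images of atoms required in $p$. So $p'$ is a condition.

We claim that $p'$ forces $\dot B\cap\dot Y\subseteq m$. If not, there are $j\in\omega$, $k\geq m$, $b\in\dot B_k$, $z\in\dot X(u)_k$ and a condition
\[
q\supseteq p'\cup b\cup\pi^x_jz\cup\{(x,j,1)\}.
\]
Let
\[
d=\{e\in E\mid\Pi e\in q\}\cup\{e\in E\cap H_x\mid\pi^x_je\in q\}.
\]
Then $p\cup b\cup z\subseteq d$. By Lemma \ref{finite} and (\ref{force}), we reach a contradiction if $d$ is coherent and has finitely many literals of each coordinate.

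If $e$ is of kind 2 and $\Pi e\in q$, then $\pi^x_je\in q$, because $(x,j,1)\in q$. Hence a literal $e\in E\cap H_x$ is in $d$ exactly when $\pi^x_je\in q$. A literal $e\in E\setminus H_x$ is in $d$ exactly when $e\in q$. Since $H_x$ contains all or none of the literals of a coordinate, the literals of each coordinate in $d$ are finite in number and do not contradict each other.

Let $r\in d$ be a promise. If $r\in H_x$ and $\pi^x_jr\in q$, then $d$ meets the requirements for $r$ because $q$ meets those for $\pi^x_jr$ and $E\cap H_x$ is closed. Otherwise $r$ is of kind 1 or 4 and $\Pi r\in q$. Its owner is then supported by $L\setminus I$, so it has the same literals in $d$ as in $q$. The guard and target of $\Pi r$ are the $\Pi$-images of those of $r$. So again $d$ meets the requirements for $r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Write $J=J_\delta$, $K_n=K^\delta_n$ and $\dot X_n=\dot X(u_n)$. Suppose $p_*$ forces that $\dot B\perp\tau$ at $J$. We must find $n$ and an extension of $p_*$ that forces $\dot B\perp\dot X_n$. As in the previous proof, choose a tail $I$ of $J$ above the root such that $L\setminus I$ supports $p_*$ and $\dot B$. Then choose $u\subseteq I$, $m$ and a tame $p\leq p_*$ that forces $\dot B\cap\dot X(u)\subseteq m$.

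Let $f_n:L\to L$ be the identity outside $I$ and embed $I$ into $K_n$, sending $u$ to $u_n$. It preserves the order on $J$, though not on $L$. We define by recursion the \emph{$n$-good} objects $e$ and the result $\rho_ne$ of applying $f_n$ to them:
\begin{itemize}
\item If $e$ is supported by $L\setminus I$, it is $n$-good and $\rho_ne=e$.
\item If $e$ is supported by $J$, it is $n$-good and $\rho_ne=\pi e$. Here $\pi\in\Gamma$ agrees with $f_n$ on a small support of $e$ inside $J$.
\item A basic marker $\langle t,w,\zeta\rangle$ with $t$ above $K_n$ is $n$-good, with image $\langle t,f_n\circ w,\zeta\rangle$.
\item A basic promise $[y,i,e]$ is $n$-good if $y$ is supported by $L\setminus I$, its point $s$ is above $K_n$, and $e$ is $n$-good. Its image is $[y,i,\rho_ne]$.
\item $\Lim_le_\alpha$ is $n$-good if $l$ is above $K_n$ and almost all $e_\alpha$ are $n$-good. Its image is $\Lim_l\rho_ne_\alpha$.
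\end{itemize}
Literals follow their coordinates. The clauses agree where they overlap, since each one replaces every point by its $f_n$-image. If $T$ supports $e$, then $f_n[T]$ supports $\rho_ne$, so the last two clauses make sense. We need three facts.

\emph{The $n$-good atoms form a closed set, and $\rho_n$ respects owners, starts, guards and targets.} This is clear for the first two clauses, and it passes to limits. In the fourth clause each $\pi^y_k$ is the identity up to $s$. So it commutes with $f_n$, preserves $n$-goodness and commutes with $\rho_n$.

\emph{Every tame object is $n$-good for all large $n$.} Objects with time in $J$ are always $n$-good, and each point above $J$ is above $K_n$ for all large $n$. Consider a tame basic object with time above $J$ that is not supported by $L\setminus I$. As in the previous proof, it is either a marker or a promise $[y,i,e]$ in which $y$ is supported by $L\setminus I$ and has its point $s$ above $J$. So the fact follows by induction, using countable completeness at limits.

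\emph{If $y\neq y'$ are tame coordinates, then $\rho_ny\neq\rho_ny'$ for all large $n$.} If both times are in $J$, a single automorphism gives both images. Otherwise let $l$ be the later time. For large $n$, $\rho_n$ sends basic coordinates of time $l$ to basic coordinates of time $l$, and members of $U_l$ to members of $U_l$. If $y,y'\in U_l$, use induction on the components and countable completeness. The remaining case is that both are basic of time $l$. Then those that are not markers are fixed, and markers go to markers. Distinct markers have distinct images for large $n$, because this is true of any two distinct points of $L$ under $f_n$.

Choose $n$ such that the atoms of $p$ are $n$-good and $\rho_n$ is injective on the coordinates mentioned in $p$. Then $\rho_n[p]$ is a condition, and it extends $p_*$. Suppose it does not force $\dot B\cap\dot X_n\subseteq m$. Then some condition $q$ includes $\rho_n[p]\cup b\cup\rho_n[z]$, where $k\geq m$, $b\in\dot B_k$ and $z\in\dot X(u)_k$. By the first fact, the set of $n$-good atoms $e$ with $\rho_ne\in q$ is coherent and has finitely many literals of each coordinate. It includes $p\cup b\cup z$. By Lemma \ref{finite}, this contradicts (\ref{force}).
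\end{proof}

\section*{There are no tight \textsf{MAD} families in the model}

We now work in $V[G]$ and assume, toward a contradiction, that $\A$ is a tight \MAD{} family.

\begin{definition}
A \emph{witness} for a type $\tau$ is an increasing sequence $\langle\dot X_\alpha\mid\alpha<\lambda\rangle\in V$ of its copies such that every $X_\alpha$ is infinite and each member of $\A$ hits $X_\alpha$ for only finitely many $\alpha$. A type is \emph{thin} if it has a witness.
\end{definition}

Each member of $\IA$ is almost disjoint from all but finitely many terms of a witness. So a copy of $\tau^*$ built on a subsequence of a witness is positive.

\begin{lemma}\label{inside}
Every positive set $Z$ includes all the copies of some thin type.
\end{lemma}

\begin{proof}
The infinite sets $A\cap Z$ with $A\in\A$ form a \MAD{} family on $Z$. It has size $\lambda$ by Proposition \ref{alarge}. Take in $V$ a sequence of names that enumerates it injectively in $V[G]$. Apply Lemma \ref{delta} with a root above a support of a name for $Z$. The resulting type is thin, and all its copies are included in $Z$ by part 2 of Lemma \ref{rec}.
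\end{proof}

Tightness allows us to combine countably many thin types into one.

\begin{lemma}\label{combine}
Let $\Sigma\in V$ be a countable set of types, at least one of them thin. There is a thin type $\tau$, with root above the roots of the members of $\Sigma$, that has the following property. Suppose that $\sigma\in\Sigma$ is thin, $J$ is an end containing the root of $\tau$, $E\subseteq\omega$, and $\sigma\subseteq^*E$ at $J$. Then all copies of $\tau$ in some tail of $J$ hit $E$.
\end{lemma}

\begin{proof}
By the ccc, there is a countable set $\Omega\in V$ of increasing $\lambda$-sequences of copies of members of $\Sigma$ that contains a witness for each thin member. Each sequence is taken together with its type. Let $\Omega_0\in V[G]$ be the set of witnesses in $\Omega$.

Working in $V$, let $\alpha<\lambda$ and let $h\in\Omega$ have type $\sigma$. Choose an increasing sequence $\langle\dot Y^h_{\alpha,i}\mid i\in\omega\rangle$ of copies of $\sigma^*$ above $J_\alpha$, each built on a subsequence of $h$. These sets are positive when $h\in\Omega_0$.

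Enumerate $\A$ injectively as $\{A_\xi\mid\xi<\lambda\}$, and write $A_F=\bigcup_{\xi\in F}A_\xi$. By tightness there are finite sets $F_\alpha$ such that $A_{F_\alpha}$ hits $Y^h_{\alpha,i}$ for all $h\in\Omega_0$ and $i\in\omega$. By the ccc there is in $V$ a sequence of countable sets $Q_\alpha\supseteq F_\alpha$. Passing to a subsequence in $V$, we may assume that the $Q_\alpha$ form a $\Delta$-system with kernel $Q$. Put $X_\alpha=A_{F_\alpha\setminus Q}$, and take in $V$ a sequence of names for these sets. Each member of $\A$ hits at most one $X_\alpha$.

Apply Lemma \ref{delta} to the countable families of names $(\dot X_\alpha,\langle\dot Y^h_{\alpha,i}\rangle_{h,i})$, with tuples that contain the tuples of the $\dot Y^h_{\alpha,i}$. Take the root $a$ above the roots of the members of $\Sigma$, and above supports of names for $\Omega_0$ and for the $A_\xi$ with $\xi\in Q$. In any copy $(\dot X,\langle\dot Y^h_i\rangle_{h,i})$ of the resulting joint type, each $\langle\dot Y^h_i\mid i\in\omega\rangle$ is again an increasing sequence of copies of the corresponding $\sigma^*$. By part 2 of Lemma \ref{rec}, every copy also satisfies:
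\begin{equation}\label{joint}
\text{For some finite }F\subseteq Q,\ X\cup A_F\text{ hits }Y^h_i\text{ for all }h\in\Omega_0\text{ and }i\in\omega.
\end{equation}
Let $\tau$ be the type given by the first component.

Let $\sigma$, $J$ and $E$ be as in the statement, and let $h\in\Omega_0$ be a witness for $\sigma$. For finite $F\subseteq Q$, part 2 of Lemma \ref{rec} shows that all copies of $\sigma$ above $a$ are almost disjoint from $A_F$. So $\sigma\subseteq^*E\setminus A_F$ at $J$. By Proposition \ref{star}, $\sigma^*\subseteq^*E\setminus A_F$ at $J$.

Choose a tail $I$ of $J$ above $a$ such that $L\setminus I$ supports names for the countably many sets $E\setminus A_F$. Take a copy of the joint type lying in $I$, and take $F$ as in (\ref{joint}). By part 1 of Lemma \ref{rec}, $Y^h_i\subseteq^*E\setminus A_F$ for some $i$. Since $X\cup A_F$ hits $Y^h_i$, the set $X$ hits $E$.

Finally, the case $J=L$ and $E=\omega$ shows that all sufficiently high copies of $\tau$ are infinite. So $\tau$ is thin.
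\end{proof}

For each $\gamma<\lambda$ there are at most $\theta$ names supported by $J_\gamma$, at most $\theta$ types with root in $J_\gamma$, and at most $\theta$ countable sets of such types in $V$. By a closure argument we can therefore choose $\delta<\lambda$ of cofinality $\theta$ with the three properties below. In them, a type is \emph{old} if its root is in $J_\delta$, and a subset of $\omega$ is \emph{old} if it has a name supported by $J_\delta$.

\begin{enumerate}
\item[(i)] Every old thin type has a witness with terms in every tail of $J_\delta$.
\item[(ii)] Every old positive set includes all the copies of some old thin type.
\item[(iii)] If the members of $\Sigma$ in Lemma \ref{combine} are old, then $\tau$ can be taken old.
\end{enumerate}

By (i) and Proposition \ref{star}, we have
\begin{equation}\label{avoid}
B\perp\tau^*\text{ at }J_\delta\quad\text{for every }B\in\IA\text{ and every old thin type }\tau.
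\end{equation}
Write $K_n$ for $K^\delta_n$, and let $J^n$ be the end that has $K_n$ as a final segment.

\begin{claim}\label{c1}
Every $C\in\IA$ is almost disjoint from some old positive set.
\end{claim}

\begin{proof}
By (ii) applied to $\omega$, there is an old thin type $\sigma$. Choose a tail $I$ of $J_\delta$ above its root such that $L\setminus I$ supports a name for $C$. By (i), $I$ contains an increasing $\omega$-sequence of copies of $\sigma^*$ built on subsequences of a witness. They are old and positive. By (\ref{avoid}) and Lemma \ref{rec}, one of them is almost disjoint from $C$.
\end{proof}

\begin{claim}\label{c2}
There is an old thin type $\tau$ such that $\tau\subseteq^*C$ at $J^n$ fails for all $n\in\omega$ and $C\in\IA$.
\end{claim}

\begin{proof}
Let $\langle n_k\mid k\in\omega\rangle$ list every natural number infinitely often. We recursively choose old positive sets $Z_k$, old thin types $\sigma_k$, and finite unions $C_k$ of members of $\A$. At step $k$, use Claim \ref{c1} to get $Z_k\perp\bigcup_{i<k}C_i$. There are two cases.

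\emph{Case 1.} There are an old thin type $\sigma$ with all its copies included in $Z_k$ and a finite union $C$ of members of $\A$ such that $\sigma\subseteq^*C$ at $J^{n_k}$. Let $\sigma_k$ and $C_k$ be such a pair.

\emph{Case 2.} There is no such pair. Put $C_k=\emptyset$, and use (ii) to get an old thin type $\sigma_k$ with all its copies included in $Z_k$.

Cover $\{\sigma_k\mid k\in\omega\}$ by a countable set $\Sigma\in V$ of old types, and take $\tau$ from (iii). Suppose that $\tau\subseteq^*C$ at $J^n$. We may assume that $C$ is a finite union of members of $\A$. Fix $k$ with $n_k=n$.

Since $\sigma_k\subseteq^*Z_k$ at $L$, all sufficiently high copies of $\tau$ hit $Z_k$. Raise the root of $\tau$, within $J_\delta$, above a support of a name for $Z_k$, and intersect each copy with $Z_k$. The result is an old thin type with all its copies included in $Z_k$, and it is $\subseteq^*C$ at $J^n$. So Case 1 held at step $k$, and $\sigma_k\subseteq^*C_k\cap Z_k$ at $J^n$.

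It follows that all copies of $\tau$ in some tail of $J^n$ hit $C_k\cap Z_k$. One of them is almost included in $C$. Hence there is $A^k\in\A$ such that $A^k\subseteq C_k$ and $A^k$ hits $C\cap Z_k$. If $k<k'$, then $Z_{k'}\perp C_k$, so the sets $A^k$ with $n_k=n$ are distinct. Thus $C$ hits infinitely many members of $\A$, which is absurd.
\end{proof}

Fix $\tau$ as in Claim \ref{c2}.

\begin{claim}\label{c3}
There is a sequence $\langle\dot Y_n\mid n\in\omega\rangle\in V$ of copies of $\tau^*$ such that $\dot Y_n$ lies in $K_n$ and $Y_n$ is positive.
\end{claim}

\begin{proof}
In $V$, choose for each $n$ an increasing sequence $\langle\dot X^n_\xi\mid\xi<\theta\rangle$ of copies of $\tau$ that is cofinal in $K_n$. For $X\in\IA$, let $c(X)$ be the finite set of members of $\A$ that hit $X$. Then $X\subseteq^*\bigcup c(X)$. By the choice of $\tau$, the partial function $\xi\mapsto c(X^n_\xi)$ takes each value on a bounded set. So there is a club in $\theta$ on which all these functions are injective. By the ccc, it includes a club from $V$. Let $\xi_0<\xi_1<\cdots$ be the first $\omega$ points of the latter. In $V$, choose $\dot Y_n$ in $K_n$ built on $\langle\dot X^n_{\xi_j}\mid j\in\omega\rangle$.

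Suppose $Y_n\in\IA$. Infinitely many $X^n_{\xi_j}$ are included in $Y_n$, and their sets $c(X^n_{\xi_j})$ are distinct subsets of the finite set $c(Y_n)$. This is impossible.
\end{proof}

By (\ref{avoid}) and Proposition \ref{gap} applied to $\tau^*$, every $B\in\IA$ is almost disjoint from one of the positive sets $Y_n$. So $\A$ is not tight, a contradiction. Together with Proposition \ref{cohen}, this proves part 1 of Theorem \ref{main}.

\section*{More properties of the model}

\begin{proposition}\label{split}
$\PP$ forces $\mathfrak{s}\leq\kappa^+$.
\end{proposition}

\begin{proof}
Choose Mathias coordinates $x_\xi=\langle t_\xi,w_\xi,\emptyset\rangle$ for $\xi<\kappa^+$, with injective labels whose sizes are cofinal in $\mu$. They own no promises. Suppose $p_*$ forces that $\dot X$ is infinite. Some label $w_\xi$ has a point $z$ outside a small support of $p_*$ and $\dot X$. With $I=\{z\}$ and $u=\emptyset$, the atoms of $p_*$ and $\dot X$ are tame, while $x_\xi$ is wild.

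Given $p\leq p_*$, take $N$ and $p_0$ from Lemma \ref{drop}. Since $p_0\leq p_*$, for arbitrarily large $i\geq N$ there is a tame $q\leq p_0$ that includes a member of $\dot X_i$. Then $p$ and $q$ have a common extension with no literal of $x_\xi$ of index $i$. Either of $(x_\xi,i,0)$ and $(x_\xi,i,1)$ can be added to it. So $p_*$ forces that $x_\xi$ splits $\dot X$.
\end{proof}

Propositions \ref{alarge} and \ref{split} give part 2 of Theorem \ref{main}. In particular $\mathfrak{s}=\mathfrak{p}\leq\mathfrak{b}$, so part 3 follows from Theorem \ref{weak}. This completes the proof of Theorem \ref{main}. It also shows that ``weakly tight'' cannot be replaced by ``tight'' in Theorem \ref{weak}.

Shelah--Stepr\={a}ns, strongly tight and raving \MAD{} families are all tight (see \cite{BGHR}), so none of them exist in the model. Combining the theorem with Kunen's construction, we obtain:

\begin{corollary}
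If a measurable cardinal is consistent, then the existence of a Cohen-indestructible \MAD{} family is independent of \textsf{ZFC}, and so is the existence of a tight \MAD{} family.
\end{corollary}

The measurable cardinal was introduced only to destroy the \MAD{} families of size less than $\mathfrak{c}$. Shelah \cite{Shelah} removed it from his proof of the consistency of $\mathfrak{d}<\mathfrak{a}$, but we do not know how to do so here.

\begin{problem}
Can a model with no tight \MAD{} families be obtained without large cardinals? Can it have $\mathfrak{c}=\omega_2$?
\end{problem}

Miller-indestructibility lies between Cohen-indestructibility and being $+$-Ramsey \cite{Guzman}. Families with the first property may fail to exist, while families with the last always exist. This leaves the intermediate case.

\begin{problem}
Does \textsf{ZFC} prove that there is a Miller-indestructible \MAD{} family?
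\end{problem}

\end{document}
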